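\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\zz}{\mathbb Z}
\newcommand{\qq}{\mathbb Q}
\newcommand{\rr}{\mathbb R}
\newcommand{\hh}{\mathbb H}
\newcommand{\oo}{\mathcal O}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\hc}{X_\Gamma}
\newcommand{\uchc}{\widetilde{X_\Gamma}}
\newcommand{\hq}{\square^n_\Gamma}
\newcommand{\cat}[1]{\operatorname{CAT}(#1)}
\newcommand{\co}{\operatorname{co}}
\newcommand{\Nm}{\operatorname{Nm}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title{Convex cocompactness of strict hyperbolization}
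\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Strict hyperbolization; convex cocompact groups; arithmetic hyperbolic manifolds; special cube complexes; virtual retractions; homological torsion.}

\begin{abstract}
We prove that the groups produced by the strict hyperbolization of Charney and Davis are convex cocompact subgroups of cocompact arithmetic lattices in $\SO(N,1)$. This strengthens the theorem of Lafont and Ruffoni that they are virtually compact special, and it holds for every compact cubical complex, with no assumption of foldability or non-positive curvature. We also carry out hyperbolization inside any given closed arithmetic hyperbolic manifold of simplest type and dimension $N\geq 4$. As a result, its finite covers realize the homology of every finite connected complex of dimension at most $N/2$ as a direct summand, and have prescribed torsion summands in all degrees from $1$ to $N-2$.
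\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

Convex cocompact groups of isometries of the real hyperbolic space $\hh^N$ are the prototypes of Gromov hyperbolic groups. In high dimensions it is difficult to construct them with prescribed topological features. Abstract hyperbolic groups with prescribed features are much easier to come by, thanks to hyperbolization. Gromov's construction (see \cite{Gro87,DJ91}) converts a simplicial complex $K$ into a non-positively curved cubical complex $\mathcal G(K)$. The construction of Charney and Davis in \cite{CD95} then converts a non-positively curved cubical complex $X$ into a locally $\cat{-1}$ space $\hc$. It replaces each cube by a hyperbolic manifold with corners, which is cut from the quotient of $\hh^n$ by an arithmetic lattice $\Gamma$.

Lafont and Ruffoni proved in \cite{LR24} that $\pi_1(\hc)$ is virtually compact special when $X$ is compact, foldable, non-positively curved, homogeneous and without boundary. They deduced the same for $X=\mathcal G(K)$, where $K$ is any finite complex. These groups are therefore linear, and by \cite{DFWZ23} they have Anosov representations into Lie groups of higher rank. Here we show that they are convex cocompact in real hyperbolic space, and lie in arithmetic lattices of the same family as $\Gamma$.

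Let $k\neq\qq$ be a totally real number field with ring of integers $\oo$, and let $\epsilon\in\oo$ be positive, with all its other conjugates negative. Set
\[
q_N=-\epsilon x_0^2+x_1^2+\dots+x_N^2,\qquad \Lambda_N=\SO_0(q_N,\oo).
\]
Then $\Lambda_N$ is a cocompact lattice in $\operatorname{Isom}^+(\hh^N)$. The lattices used by Charney and Davis are torsion-free principal congruence subgroups of $\Lambda_n$.

\begin{theorem}\label{mainthm1}
Let $n\geq 2$ and let $\Gamma<\Lambda_n$ be any of the hyperbolizing lattices constructed by Charney and Davis. Let $X$ be any compact cubical complex of dimension at most $n$. Then each component of $\hc$ is aspherical, and its fundamental group $G$ is isomorphic to a convex cocompact subgroup of $\Lambda_N$, for some $N$. In particular, $G$ is Gromov hyperbolic and virtually compact special.
\end{theorem}

For $X=\mathcal G(K)$ the last sentence is \cite[Theorem 1.2]{LR24}. Note that $\Gamma$ is chosen before $X$, and that the whole group $G$ embeds, not only a subgroup of finite index. Moreover, $X$ need not be foldable or non-positively curved, so even the asphericity of $\hc$ requires a proof. We do not use \cite{LR24}; the main external input is Wise's theorem on quasiconvex hierarchies.

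The dimension $N$ in Theorem~\ref{mainthm1} depends on $X$, and we have no general bound for it. If the hyperbolizing cube is allowed to depend on $X$, then for a large class of complexes we obtain the optimal dimension, and the ambient lattice can be prescribed. See \S\ref{sec:background} for the terminology.

\begin{theorem}\label{mainthm2}
Let $n\geq 2$ and let $M$ be a closed arithmetic hyperbolic manifold of simplest type, of dimension $N\geq 2n$. Let $X$ be a compact connected cubical complex which folds to $\square^n$ and has no self-osculating hyperplane. Then there is a hyperbolizing lattice $\Gamma<\SO_0(n,1)$ such that $\hc$ embeds as a retract in a finite cover of $M$, and $\pi_1(\hc)$ is convex cocompact in $\operatorname{Isom}(\hh^N)$. The bound $N\geq 2n$ is optimal for every $n$.
\end{theorem}

The closest earlier results that we know concern low-dimensional groups or branched covers. Convex cocompact representations were constructed for groups acting on certain polygonal complexes by Bourdon, Kapovich, and Desgroseilliers--Haglund (see \cite{Bou97,Kap05,DH13}). Douba, Lee, Marquis and Ruffoni realized in \cite{DLMR26} a subdivision of any finite complex of dimension at most $3$ as the nerve of a convex cocompact reflection group contained in a cocompact arithmetic lattice. Their construction is based on the right-angled $120$-cell, which has no analogue in higher dimensions. For branched covers see \cite[\S3.7]{GT87} and \cite{Dou26}, and for almost geodesic hypersurfaces in arithmetic manifolds see \cite{HJ26}. Virtual specialness of related hyperbolizations is studied in \cite{AOS24}. Bustamante, Reyes and Riolo constructed many new hyperbolizing cubes in \cite{BRR26}, and obtained closed hyperbolic manifolds by hyperbolizing flat cubical complexes.

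\subsection{The main arguments}
Both theorems are proved by mapping the universal cover $\uchc$ to a hyperbolic space, isometrically on each cell and with a definite angle between adjacent cells. This is a relative of bending and of the combination theorems for convex hyperbolic manifolds (see \cite{JM87,BC08}).

\begin{proof}[Proof of Theorem~\ref{mainthm1}]
Suppose that disjoint faces of a cell of $\uchc$ are at distance at least $w$, where $\cosh w>3$. Then any map that bends at right angles is an injective quasi-isometric embedding (see Proposition~\ref{prop:bent}). The threshold depends neither on $X$ nor on the dimension, and a norm estimate shows that all the lattices of Charney and Davis exceed it (see Lemma~\ref{lem:wide}). Applying this to the boundary of a single cube, and adding the cubes of $X$ one at a time, we find that $\hc$ is aspherical (see Proposition~\ref{prop:aspherical}).

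To construct a bent map, we label the directions of each cell by elements of a $G$-set $A$, and introduce one coordinate for each label (see Proposition~\ref{prop:rep}). The hyperplanes of $X$ provide a labelling in which $A$ may be infinite (see Lemma~\ref{lem:blocks}). The resulting action on an infinite-dimensional hyperbolic space shows that $G$ is hyperbolic and has a quasiconvex hierarchy, so $G$ is virtually compact special (see Proposition~\ref{prop:vcs}). Separability then allows us to replace $A$ by a finite quotient. The corresponding representation is finite-dimensional, integral, faithful and convex cocompact (see Theorem~\ref{thm:general}). Lemma~\ref{lem:symmetric} ensures that all of this applies whether or not $X$ is foldable.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mainthm2}]
The quadratic space defining $M$ contains $n$ pairwise orthogonal positive definite rational planes, one for each direction of $\square^n$. To the hyperplanes of $X$ dual to the $i$th direction we assign distinct rational rotations of the $i$th plane. Lemma~\ref{lem:deep} provides a hyperbolizing lattice which is conjugated into $\pi_1(M)$ by the products of these rotations, and which is wide enough for the angles between them. This gives a $\pi_1$-injective map $\hc\to M$, which lifts to the inclusion of a retract in a finite cover (see Proposition~\ref{prop:embed}). Optimality is Proposition~\ref{prop:sharp}.
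\end{proof}

\subsection{Finite covers of arithmetic manifolds}
By \cite{Ont20}, the cohomology ring of a finite complex embeds in that of a closed manifold with curvatures arbitrarily close to $-1$. By \cite[\S1.2]{LR24} the fundamental group can be taken to be virtually compact special. We can make the curvature constant, and prescribe the commensurability class. The next two statements are proved in \S\ref{subsec:homology}.

\begin{corollary}\label{cor:homology}
Let $M$ be a closed arithmetic hyperbolic manifold of simplest type, of dimension $N\geq 4$. Let $K$ be a finite connected simplicial complex with $2\dim K\leq N$. Then there are a finite cover $M'$ of $M$ and a map $M'\to K$ which is split surjective on homology and split injective on cohomology, with any constant coefficients. In particular, $H^*(K;R)$ is a subring of $H^*(M';R)$ for every ring $R$.
\end{corollary}

\begin{corollary}\label{cor:torsion}
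Let $M$ be as in Corollary~\ref{cor:homology} and let $T$ be a finite abelian group. Then $M$ has an orientable finite cover $M'$ such that $T$ is a direct summand of $H_j(M';\zz)$ for every $j$ with $1\leq j\leq N-2$.
\end{corollary}

The other homology groups of a closed orientable manifold are torsion-free. Prescribed torsion in $H_1$ was obtained by Sun in \cite{Sun15} for closed hyperbolic $3$-manifolds, and by Chu and Groves in \cite[Corollary 1.2]{CG20} for the manifolds considered here. The idea of transferring homology from an immersed complex through a virtual retraction comes from Sun's work.

\subsection{Classical applications of hyperbolization}
The examples obtained by strict hyperbolization, many of which are listed in \cite[\S1.2]{LR24}, now give convex cocompact groups. We record two instances.

\begin{corollary}
For every $\delta>0$ and $n\geq4$ there is a closed Riemannian $n$-manifold with sectional curvatures in $[-1-\delta,-1]$ and a non-zero rational Pontryagin class, whose fundamental group is a convex cocompact subgroup of some $\Lambda_N$.
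\end{corollary}

These are the manifolds of Ontaneda \cite{Ont20}. They can be taken to be homeomorphic to $\mathcal G(K)_\Gamma$, for a smooth triangulation $K$ and a sufficiently deep $\Gamma$ (see also \cite[\S1]{BRR26}), so Theorem~\ref{thm:general} applies.

\begin{corollary}
Let $S$ be a closed connected orientable PL manifold of positive dimension which bounds a compact orientable PL manifold. Then the tree of manifolds $\mathcal X(S)$ is homeomorphic to the limit set of a convex cocompact subgroup of some $\Lambda_N$.
\end{corollary}

Indeed, \'Swi\k{a}tkowski obtained $\mathcal X(S)$ in \cite{Swi20} as the Gromov boundary of a strictly hyperbolized group. The trees of manifolds realized as limit sets in \cite{DLMR26} have dimension at most $3$.

\subsection*{Structure of the paper}
In \S\ref{sec:background} we review the hyperbolization procedure and estimate the width of the Charney--Davis lattices. The embedding criterion is proved in \S\ref{sec:bent}. It is applied in \S\ref{sec:rep} to an arbitrary cubical complex, and in \S\ref{sec:inside} to a prescribed arithmetic manifold.

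\subsection*{Common terminology and notation}
\begin{itemize}
\item The hyperbolizing lattice $\Gamma$, its width, the hyperbolizing cube $\hq$, and its universal cover $P$ (\S\ref{subsec:cube}).
\item The hyperbolized complex $\hc$ and its cells (\S\ref{subsec:complex}).
\item The set $\co(\sigma)$ of cells that have $\sigma$ as a facet, and the normal vectors $\nu_s$ (\S\ref{subsec:criterion}).
\item The set of labels $A(\sigma)$ of a cell (\S\ref{subsec:labels}).
\end{itemize}

\section{Cubical complexes and strict hyperbolization}\label{sec:background}

This section fixes our conventions. In \S\ref{subsec:cube} and \S\ref{subsec:complex} we recall the construction of \cite{CD95}, in \S\ref{subsec:CD} we prove two facts about the lattices used there, and in \S\ref{subsec:special} we state the results on special groups that we need.

\subsection{Cubical complexes}
In a \textit{cubical complex} we require that cubes are embedded and that links of vertices are simplicial complexes. Two cubes may meet in a union of faces. A map is \textit{combinatorial} if it sends each cube isometrically onto a cube. It is an \textit{immersion} if, in addition, distinct cubes that intersect have distinct images; equivalently, it is locally injective. An immersion need not be a local isometry.

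A \textit{folding} is a combinatorial map $f:X\to\square^n=[0,1]^n$. An edge has \textit{color} $i$ if its image is parallel to the $i$th axis. A hyperplane \textit{self-osculates} if it is dual to two distinct edges with a common vertex. A \textit{facet} is a face of codimension one.

\subsection{The hyperbolizing cube}\label{subsec:cube}
Let $e_0,\dots,e_n$ be an orthogonal basis of $\rr^{n,1}$ with $e_0$ timelike, and let $H_i=\hh^n\cap e_i^\perp$ for $i=1,\dots,n$. Let $\Gamma<\SO_0(n,1)$ be a torsion-free cocompact lattice, and let $Y_i$ be the image of $H_i$ in $M_\Gamma=\hh^n/\Gamma$. We call $\Gamma$ a \textit{hyperbolizing lattice} if the $Y_i$ are closed, embedded, two-sided and pairwise orthogonal, their union has connected complement, and $Y_1\cap\dots\cap Y_n$ is one point. We do not include any symmetry in this definition.

Cutting $M_\Gamma$ along the $Y_i$ gives a compact hyperbolic manifold with right-angled corners, the \textit{hyperbolizing cube} $\hq$. The Pontryagin--Thom construction gives a map $g:\hq\to\square^n$ under which the preimages of $\{x_i=0\}$ and $\{x_i=1\}$ are the positive and the negative side of $Y_i$. For a face $F$ of $\square^n$ we write $F_\Gamma=g^{-1}(F)$. This is a totally geodesic orientable manifold with corners, possibly disconnected.

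The universal cover of $\hq$ is a right-angled convex polyhedron $P\subseteq\hh^n$, namely the closure of a component of the complement of the hyperplanes $\gamma H_i$, $\gamma\in\Gamma$. The faces of $P$ are the components of the preimages of the $F_\Gamma$. We say that $\Gamma$ has \textit{width at least $w$} if any two distinct hyperplanes of the form $\gamma H_i$ are either orthogonal or at distance at least $w$.

\begin{lemma}\label{lem:faces}
Let $Q\subseteq\hh^n$ be a convex polyhedron in which the hyperplanes supporting two distinct facets are always orthogonal or at distance at least $w>0$. Then disjoint faces of $Q$ are at distance at least $w$.
\end{lemma}
\begin{proof}
The inward unit normals of distinct facets satisfy $\ip{\nu}{\nu'}\leq0$. Take two faces at distance less than $w$, and let $\nu_1,\dots,\nu_r$ be the normals of the facets that contain at least one of them. These vectors are orthonormal. For $x\in Q$, the vector $x'=x-\sum_j\ip{x}{\nu_j}\nu_j$ is timelike, lies in the same cone as $x$, and is orthogonal to each $\nu_j$. For any other inward normal $\nu$ we have $\ip{x'}{\nu}\geq\ip{x}{\nu}\geq0$. So a positive multiple of $x'$ lies in both faces.
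\end{proof}

\subsection{The hyperbolized complex}\label{subsec:complex}
The symmetry group $B_n$ of $\square^n$ acts on $\hh^n$ by signed permutations of the unit normals of the $H_i$. If it normalizes $\Gamma$, then it acts on $\hq$, permuting the $F_\Gamma$ as it permutes the faces $F$. We call $\Gamma$ \textit{symmetric} if this holds and every element of $B_n$ that fixes a face $F$ pointwise also fixes $F_\Gamma$ pointwise.

Let $X$ be a cubical complex of dimension at most $n$. We say that $X$ is \textit{compatible} with $\Gamma$ if $X$ is equipped with a folding $f:X\to\square^n$, or if $\Gamma$ is symmetric. For a cube $C$ of $X$, in the first case we set $C_\Gamma=f(C)_\Gamma$. In the second case we identify $C$ with any face $F$ of the same dimension and set $C_\Gamma=F_\Gamma$; different identifications give canonically isometric results. Gluing the spaces $C_\Gamma$ according to the inclusions between cubes gives the \textit{hyperbolized complex} $\hc$, which we endow with its length metric.

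In the first case $\hc$ is the fiber product of $f$ and $g$, so it comes with a map $g_X:\hc\to X$. A combinatorial map $Y\to X$ induces a map $Y_\Gamma\to\hc$, where the folding of $X$, if one is used, is pulled back to $Y$. A \textit{cell} of a covering space of $\hc$ is a component of the preimage of some $C_\Gamma$.

\subsection{The Charney--Davis lattices}\label{subsec:CD}
Let $e_0,\dots,e_n$ be the standard basis for $q_n$. For a non-zero ideal $I\subseteq\oo$, let $\Gamma(I)$ be the group of elements of $\Lambda_n$ congruent to the identity modulo $I$. A \textit{Charney--Davis lattice} is a hyperbolizing lattice contained in some $\Gamma(I)$ with $2\notin I$.

The lattices of \cite[\S6]{CD95} are torsion-free groups of the form $\Gamma(I)$. They satisfy $2\notin I$, since otherwise $\Gamma(I)$ would contain the involution that changes the signs of $x_1$ and $x_2$. Our definition also includes all their hyperbolizing subgroups of finite index, such as those of \cite{BRR26}.

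\begin{lemma}\label{lem:wide}
A Charney--Davis lattice has width at least $w$, for some $w$ with $\cosh w>3$.
\end{lemma}
\begin{proof}
Let $u=\gamma e_i$ and $v=\gamma'e_j$ be normal to distinct hyperplanes which are not orthogonal, and let $a=\ip uv\in\oo\setminus\{0\}$. The other conjugates of $q_n$ are positive definite, so the other conjugates of $a$ lie in $(-1,1)$. Hence $|a|>1$, and $|a|$ is the hyperbolic cosine of the distance between the hyperplanes. Such integers $a$ form a closed discrete subset of $\rr$, so it suffices to rule out $|a|\leq3$.

Suppose $|a|\leq 3$. If $i\neq j$, then $a\in I$. Thus $|\oo/I|\leq|\Nm(a)|<3$, which gives $2\in I$, a contradiction.

If $i=j$, then $u\equiv v$ modulo $I$, so $2(1-a)=q_n(u-v)\in I^2$. Choose a prime $\mathfrak p$ with $v_{\mathfrak p}(I)>v_{\mathfrak p}(2)$. Then $v_{\mathfrak p}(1-a)\geq v_{\mathfrak p}(2)+2$. Whether or not $\mathfrak p$ divides $2$, this gives $|\Nm(1-a)|\geq8$. Let $d=[k:\qq]$. If $d=2$, then $|\Nm(1-a)|<4\cdot2=8$. If $d\geq3$, then the inequality $t^2(1-t^2)\leq 1/4$ gives
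\[
|\Nm(1-a)|\leq|\Nm(a^2(1-a^2))|\leq 72\cdot4^{1-d}<8 .
\]
In both cases we have a contradiction.
\end{proof}

\begin{lemma}\label{lem:symmetric}
A hyperbolizing lattice of the form $\Gamma=\Gamma(I)$ is symmetric.
\end{lemma}
\begin{proof}
Clearly $B_n$ normalizes $\Gamma$. Up to the action of $B_n$, a face has the form $F=\{x_i=0 \text{ for } i\in S\}$. Its pointwise stabilizer is generated by the transpositions $t=(i\,j)$ with $i,j\in S$. Let $z\in F_\Gamma$ lie over $x\in M_\Gamma$, and lift $x$ to $\tilde x\in\gamma H_i\cap\gamma'H_j$. The vector $v=\gamma e_i-\gamma'e_j$ has $q_n(v)=2$. So the reflection $r$ in $v$ is integral, fixes $\tilde x$, and is congruent to $t$ modulo $I$. Therefore $tr\in\Gamma$, and $t$ fixes $x$. The point $z$ is determined by $x$ and by a choice of side for each $Y_l$ through $x$. Since $t$ exchanges the positive sides of $Y_i$ and $Y_j$, and preserves each side of the other $Y_l$, it fixes $z$.
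\end{proof}

\subsection{Special groups}\label{subsec:special}
A group is \textit{compact special} if it is the fundamental group of a compact cube complex with a local isometry to a Salvetti complex. An arithmetic lattice of $\operatorname{Isom}(\hh^N)$ is \textit{of simplest type} if it is commensurable with the group of integral isometries of a quadratic form over a totally real field, which has signature $(N,1)$ and whose other conjugates are definite.

\begin{theorem}\label{thm:special}
Let $G$ be a Gromov hyperbolic group.
\begin{enumerate}
\item\label{item:BHW} If $G$ is a cocompact arithmetic lattice of simplest type, then it is virtually compact special \textup{(\cite{BHW11}, \cite[Theorem 1.6]{HW12})}.
\item\label{item:HW} If $G$ is virtually compact special, then its quasiconvex subgroups are separable and virtually compact special. If $G$ is compact special, then each quasiconvex subgroup is a retract of a subgroup of finite index \textup{(\cite[\S\S6--7]{HW08}, \cite{Hag08})}.
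\item\label{item:Wise} If $G$ is the fundamental group of a finite graph of virtually compact special groups, and the edge groups are quasiconvex in $G$, then $G$ is virtually compact special \textup{(\cite[Theorem 13.3]{Wis21}, \cite[Theorem 10.2]{AGM16})}.
\end{enumerate}
\end{theorem}

We also use Scott's criterion from \cite{Sco78}: a compact subset of the cover of a manifold corresponding to a separable subgroup embeds in an intermediate finite cover. Finally, recall that a finitely generated subgroup of $\operatorname{Isom}(\hh^N)$ is convex cocompact if and only if its orbit maps are quasi-isometric embeddings.

\section{Bent maps}\label{sec:bent}

In this section we give a local condition under which a piecewise isometric map to a hyperbolic space is a quasi-isometric embedding. The target $\hh$ is one sheet of the hyperboloid in a space $W$, which is the orthogonal sum of a negative line and a positive definite space of arbitrary dimension. Any finite subset of $\hh$ lies in a finite-dimensional hyperbolic subspace. So $\hh$ is geodesic and Gromov hyperbolic, and the usual trigonometry applies. Throughout the section we fix $\theta\in(0,\pi/2]$ and $w>0$ such that
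\begin{equation}\label{eq:threshold}
\cosh(w/2)\sin(\theta/2)>1 .
\end{equation}
For $\theta=\pi/2$ this says exactly that $\cosh w>3$.

\subsection{Broken geodesics}
Estimates of the following kind are classical. We give a proof because we need the precise threshold \eqref{eq:threshold}.

\begin{lemma}\label{lem:broken}
There are $\lambda,c>0$ with the following property. Let $p_0,\dots,p_m\in\hh$, with $m\geq1$ and $\ell_j=d(p_{j-1},p_j)>0$. Suppose that $\ell_j\geq w$ for $1<j<m$, and that the angle at $p_j$ between $p_{j-1}$ and $p_{j+1}$ is at least $\theta$ for $0<j<m$. Then $p_m\neq p_0$ and $d(p_0,p_m)\geq\lambda\sum_j\ell_j-c$.
\end{lemma}
\begin{proof}
Let $\alpha$ be the angle of parallelism of $w/2$, so that $\sin\alpha=1/\cosh(w/2)$ and $\cos\alpha=\tanh(w/2)$. By \eqref{eq:threshold}, the angle $\beta=\theta-\alpha$ satisfies $\alpha<\beta<\pi/2$. Set
\[
h(\ell)=\cosh\ell-\cos\beta\sinh\ell=\sin^2(\beta/2)e^{\ell}+\cos^2(\beta/2)e^{-\ell}.
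\]
Since $\cos\beta<\tanh(w/2)$, we have $h(w)>1$. The function $\log h$ is convex and vanishes at $0$. So $h(\ell)\geq e^{\lambda\ell}$ for $\ell\geq w$, where $\lambda=w^{-1}\log h(w)\in(0,1)$.

We claim that for $0<j<m$ we have $p_j\neq p_0$, and the angle at $p_j$ between $p_0$ and $p_{j-1}$ is less than $\alpha$. This is clear for $j=1$. If it holds for $j$, then the angle at $p_j$ between $p_0$ and $p_{j+1}$ exceeds $\beta$. Hence $p_{j+1}\neq p_0$, and the law of cosines gives
\begin{equation}\label{eq:growth}
\cosh d(p_0,p_{j+1})\geq h(\ell_{j+1})\cosh d(p_0,p_j).
\end{equation}
Suppose $j+1<m$, so that $\ell_{j+1}\geq w$. If the triangle $p_0p_jp_{j+1}$ had angle at least $\alpha$ at $p_{j+1}$ as well as at $p_j$, then neither $[p_j,p_0]$ nor $[p_{j+1},p_0]$ would meet the perpendicular bisector of $[p_j,p_{j+1}]$. This is impossible, so the claim follows.

The case $j=m-1$ gives $p_m\neq p_0$. Multiplying the inequalities \eqref{eq:growth}, we get $\cosh d(p_0,p_m)\geq\frac12\sin^2(\beta/2)\exp(\lambda\sum_j\ell_j)$, which gives the estimate.
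\end{proof}

\subsection{An embedding criterion}\label{subsec:criterion}
A \textit{right-angled complex} is a connected space $Z$ with a locally finite cover by closed subspaces, called cells, satisfying the following conditions.
\begin{itemize}
\item Each cell is identified with a right-angled convex hyperbolic polyhedron, possibly non-compact and with infinitely many faces.
\item Each face of a cell, with the induced metric, is a cell.
\item Each point lies in the interior of exactly one cell, its \textit{carrier}.
\end{itemize}
We give $Z$ the length metric. It has \textit{width at least $w$} if in each cell disjoint faces are at distance at least $w$. We write $\co(\sigma)$ for the set of cells that have $\sigma$ as a facet.

Let $\varphi:Z\to\hh$ restrict to an isometric embedding of each cell. For $s\in\co(\sigma)$, let $\nu_s\in W$ be the inward unit normal of $\varphi(\sigma)$ in $\varphi(s)$. We say that $\varphi$ is \textit{$\theta$-bent} if each set $\co(\sigma)$ can be partitioned into classes so that, for distinct $s,t\in\co(\sigma)$,
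\begin{itemize}
\item if $s,t$ are in different classes, then $\nu_s$ and $\nu_t$ are orthogonal;
\item if $s,t$ are in the same class, then no cell contains both, and the angle between $\nu_s$ and $\nu_t$ is at least $\theta$.
\end{itemize}
For example, if the $\nu_s$ are orthonormal for each $\sigma$, then $\varphi$ is $\pi/2$-bent.

\begin{proposition}\label{prop:bent}
If $Z$ has width at least $w$ and $\varphi:Z\to\hh$ is $\theta$-bent, then $\varphi$ is injective and is a quasi-isometric embedding.
\end{proposition}
\begin{proof}
The map $\varphi$ is $1$-Lipschitz. Let $x\neq y$ be points of $Z$. Choose cells $\tau_1,\dots,\tau_m$ with $x\in\tau_1$, $y\in\tau_m$ and $\tau_j\cap\tau_{j+1}\neq\varnothing$, with $m$ as small as possible. Set $p_0=x$ and $p_m=y$. Then choose $p_j\in\tau_j\cap\tau_{j+1}$ so as to minimize $\sum_j\ell_j$, where $\ell_j$ is the distance from $p_{j-1}$ to $p_j$ in $\tau_j$. The minimum exists because cells are proper and closed. Since $m$ is minimal, each $\ell_j$ is positive. We check that the points $\varphi(p_j)$ satisfy the hypotheses of Lemma~\ref{lem:broken}.

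Let $1<j<m$. The carriers of $p_{j-1}$ and $p_j$ are faces of $\tau_j$, contained in $\tau_{j-1}$ and $\tau_{j+1}$ respectively. These two cells are disjoint by minimality of $m$. Hence $\ell_j\geq w$.

Now let $0<j<m$ and let $\sigma$ be the carrier of $p_j$. Let $S$ and $S'$ be the sets of elements of $\co(\sigma)$ contained in $\tau_j$ and $\tau_{j+1}$ respectively. The unit vectors at $\varphi(p_j)$ pointing to $\varphi(p_{j-1})$ and $\varphi(p_{j+1})$ have orthogonal decompositions
\[
u=u_0+\sum_{s\in S}u_s\nu_s,\qquad u'=u_0'+\sum_{t\in S'}u'_t\nu_t ,
\]
with $u_0,u'_0$ tangent to $\varphi(\sigma)$ and $u_s,u_t'\geq0$. We may move $p_j$ in any direction along $\sigma$, so the first variation formula gives $u_0'=-u_0$. For $s\in S\cap S'$ we may also move $p_j$ into $s$, in the direction $\nu_s$. The derivative of the length is then $-u_s-u'_s$, so $u_s=u_s'=0$. Therefore
\[
\ip{u}{u'}\leq-|u_0|^2+\cos\theta\sum u_su'_t ,
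\]
where the sum is over the pairs of distinct $s\in S$ and $t\in S'$ in the same class. A class contains at most one element of $S$ and at most one of $S'$. So the sum is at most $1$ by the Cauchy--Schwarz inequality, and the angle between $u$ and $u'$ is at least $\theta$.

By Lemma~\ref{lem:broken}, $\varphi(x)\neq\varphi(y)$ and $d(\varphi(x),\varphi(y))\geq\lambda\sum_j\ell_j-c\geq\lambda\, d(x,y)-c$.
\end{proof}

\section{Convex cocompact representations}\label{sec:rep}

In this section $\Gamma$ is a Charney--Davis lattice, $w$ is given by Lemma~\ref{lem:wide}, and $X$ is a compact cubical complex compatible with $\Gamma$. We fix a component of $\hc$, and denote by $\uchc$ its universal cover and by $G$ its fundamental group. The topology of $\uchc$ is studied in \S\ref{subsec:aspherical}. In \S\ref{subsec:labels} we turn labellings into representations, and in \S\ref{subsec:blocks} and \S\ref{subsec:finite} we construct labellings.

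\subsection{Asphericity and immersions}\label{subsec:aspherical}

\begin{lemma}\label{lem:boundary}
For each cube $C$, the inclusion $(\partial C)_\Gamma\to C_\Gamma$ is $\pi_1$-injective on each component.
\end{lemma}
\begin{proof}
Let $Z$ be the universal cover of a component of $(\partial C)_\Gamma$, and lift the inclusion in $\hq$ to a map $\varphi:Z\to P$. Each cell of $Z$ is mapped to a face of $P$ by a covering map, hence by an isometry. So $Z$ is a right-angled complex, of width at least $w$ by Lemma~\ref{lem:faces}. Distinct elements of $\co(\sigma)$ are sent to distinct faces of $P$, so their normals are orthogonal. By Proposition~\ref{prop:bent}, $\varphi$ is injective. A non-trivial element in the kernel on $\pi_1$ would give two points of $Z$ with the same image.
\end{proof}

\begin{proposition}\label{prop:aspherical}
The following hold.
\begin{enumerate}
\item Each component of $\hc$ is aspherical.
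\item\label{item:immersion} Let $Y\to X$ be an immersion of a compact cubical complex. Then on each component the map $Y_\Gamma\to\hc$ lifts to an injective map of universal covers. In particular, it is $\pi_1$-injective.
\end{enumerate}
\end{proposition}
\begin{proof}
We use induction on the number of cubes of $X$, the case $\dim X=0$ being trivial. Let $C$ be a cube of maximal dimension, and let $X'$ be obtained by removing its interior. Then $\hc$ is obtained by attaching the manifold $C_\Gamma$ to $X'_\Gamma$ along its boundary $(\partial C)_\Gamma$. This is a graph of spaces whose vertex spaces are the components of $X'_\Gamma$ and of $C_\Gamma$, and whose edge spaces are the components of $(\partial C)_\Gamma$. The components of $C_\Gamma$ are covered by faces of $P$, and the other spaces are aspherical by induction. The edge maps are $\pi_1$-injective, by Lemma~\ref{lem:boundary} on one side and by induction applied to $\partial C\to X'$ on the other. So the components of $\hc$ are aspherical (see \cite{SW79}).

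Let $Y'\subseteq Y$ be the preimage of $X'$, and let $C_1,\dots,C_r$ be the cubes that map onto $C$. In the same way, $Y_\Gamma$ is a graph of spaces, with vertex spaces the components of $Y'_\Gamma$ and of the $(C_i)_\Gamma$. The maps $(\partial C_i)_\Gamma\to Y'_\Gamma$ are $\pi_1$-injective because their compositions with $Y'_\Gamma\to X'_\Gamma$ are. A lift $\psi:\widetilde{Y_\Gamma}\to\uchc$ is thus a map of trees of spaces. It is injective on each vertex space over $Y'_\Gamma$, by induction. It maps each vertex space over some $(C_i)_\Gamma$ homeomorphically onto a vertex space over $C_\Gamma$.

We claim that the map of underlying trees is locally injective. At a vertex of the second kind this is clear, since the incident edges are the boundary components of the vertex space. Let $Z$ be a vertex space of the first kind. Suppose that two distinct edges at $Z$, leading to vertex spaces $\tau_1\neq\tau_2$, have the same image. The two edge spaces lie in $Z$ and are mapped onto the same set, so they coincide. Hence $\tau_1$ and $\tau_2$ intersect. They must then lie over distinct cubes $C_i$ and $C_l$ which intersect, contrary to the definition of an immersion.

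So the map of trees is injective. Each point of $\uchc$ lies either in a unique vertex space over $X'_\Gamma$ or in the interior of a unique vertex space over $C_\Gamma$. The analogous partition of $\widetilde{Y_\Gamma}$ is respected by $\psi$, and therefore $\psi$ is injective.
\end{proof}

Applying \eqref{item:immersion} to the inclusion of a cube, we see that each cell of $\uchc$ is a copy of a face of $P$. So $\uchc$ is a right-angled complex of width at least $w$.

\subsection{From labellings to representations}\label{subsec:labels}
A \textit{labelling} consists of a $G$-set $A$ and a $G$-equivariant assignment of a subset $A(\sigma)\subseteq A$ to each cell $\sigma$ of $\uchc$, such that
\begin{enumerate}
\item[(L1)] $|A(\sigma)|=\dim\sigma$;
\item[(L2)] if $\sigma\subseteq\tau$, then $A(\sigma)\subseteq A(\tau)$;
\item[(L3)] if $s,t\in\co(\sigma)$ are distinct, then $A(s)\neq A(t)$.
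\end{enumerate}
Adding unused labels fixed by $G$, we may always assume that $|A|\geq n$.

\begin{proposition}\label{prop:rep}
A labelling determines an isometric action of $G$ on a hyperbolic space $\hh$, and an equivariant map $\varphi:\uchc\to\hh$ which is isometric on cells and whose normals $\nu_s$, $s\in\co(\sigma)$, are orthonormal for each $\sigma$. If $|A|=N$ is finite, then $\hh=\hh^N$ and $G$ acts through a homomorphism to $\mathrm O(q_N,\oo)$.
\end{proposition}
\begin{proof}
Identify a cell $\sigma$ with a face of $P$, by lifting its projection to $\hq$. Let $V_\sigma$ be the linear span of this face, and let $L_\sigma=V_\sigma\cap\oo^{n+1}$. Two such identifications differ by an element of $\Gamma$, or of $\Gamma B_n$ in the symmetric case. These groups preserve $\oo^{n+1}$, so the pair $(V_\sigma,L_\sigma)$ depends only on $\sigma$. If $\sigma\subseteq\tau$, there are orthogonal decompositions
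\begin{equation}\label{eq:split}
V_\tau=V_\sigma\oplus\bigoplus_s\rr\, n_s,\qquad L_\tau=L_\sigma\oplus\bigoplus_s\oo\, n_s .
\end{equation}
Here $s$ ranges over the elements of $\co(\sigma)$ contained in $\tau$, and $n_s\in V_s$ is the inward unit normal of $\sigma$ in $s$. The second decomposition holds because each $n_s$ has the form $\pm\gamma e_i$, so it is an integral vector of norm one. For the same reason, $(\oo^{n+1},q_n)$ is the orthogonal sum of $L_\sigma$ and $n-\dim\sigma$ copies of $(\oo,x^2)$.

Define
\[
W_\sigma=V_\sigma\oplus\bigoplus_{a\in A\setminus A(\sigma)}\rr\, b_a ,
\]
where the sum is orthogonal and the $b_a$ are unit vectors. For $s\in\co(\sigma)$, let $a(s)$ be the only element of $A(s)\setminus A(\sigma)$. If $\sigma\subseteq\tau$, then by (L1)--(L3) the map $s\mapsto a(s)$ is a bijection from the index set in \eqref{eq:split} to $A(\tau)\setminus A(\sigma)$. So we obtain a bijective isometry $W_\sigma\to W_\tau$, which is the inclusion on $V_\sigma$, sends $b_{a(s)}$ to $n_s$ for $s\subseteq\tau$, and sends $b_a$ to $b_a$ for $a\notin A(\tau)$.

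These isometries are compatible with composition. Indeed, let $\sigma\subseteq\tau\subseteq\upsilon$. The only vectors to check are the $b_a$ with $a\in A(\upsilon)\setminus A(\tau)$. Write $a=a(s)$ with $s\in\co(\sigma)$, and let $t\in\co(\tau)$ be the face of $\upsilon$ spanned by $\tau$ and $s$. Then $a(t)=a$ by (L2), and $n_t=n_s$ in $V_\upsilon$ because $\upsilon$ is right-angled.

A point with carrier $\sigma$ has a neighborhood in which all carriers contain $\sigma$. So we have defined a local system of quadratic spaces on $\uchc$, whose stalk at such a point is $W_\sigma$. As $\uchc$ is simply connected, all the $W_\sigma$ are canonically identified with the space $W$ of global sections. The group $G$ acts on the local system through its actions on cells and on $A$, hence it acts on $W$.

The inclusions $\sigma\subseteq V_\sigma\subseteq W$ agree on common faces. They define an equivariant map $\varphi$ to the hyperboloid of $W$, whose image lies in one sheet $\hh$ by connectedness. For $s\in\co(\sigma)$ we have $\nu_s=b_{a(s)}\in W_\sigma$, and these vectors are orthonormal by (L3).

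Finally, by \eqref{eq:split} the modules $L_\sigma\oplus\bigoplus_a\oo\, b_a$ are all identified with one $G$-invariant submodule of $W$. If $|A|=N$, this is the orthogonal sum of $L_\sigma$ and $N-\dim\sigma$ copies of $(\oo,x^2)$, so it is isometric to $(\oo^{N+1},q_N)$.
\end{proof}

\subsection{The labelling by blocks}\label{subsec:blocks}
A \textit{direction} of a cube is a class of parallel edges of it. Take a copy $(C,d)$ of $C$ for each cube $C$ of $X$ and each direction $d$ of $C$. Glue $(C',d')$ to the face $C'$ of $(C,d)$ whenever $C'\subseteq C$ and $d'\subseteq d$. The resulting complex $E$ is the usual interval bundle over the disjoint union of the hyperplanes of $X$. We call the cubes $(C,d)$ \textit{vertical}, and the other cubes of $E$ \textit{horizontal}. Each horizontal cube is a facet of exactly one vertical cube.

The natural map $E\to X$ is an immersion. Indeed, a vertex of $E$ is an edge $e$ of $X$ with a chosen endpoint $v$. Since the link of $v$ is simplicial, the link of this vertex is mapped isomorphically onto the closed star of $e$ in the link of $v$.

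A \textit{block} is a component of the fiber product $E_\Gamma\times_{\hc}\uchc$. By Proposition~\ref{prop:aspherical}, each block is the universal cover of a component of $E_\Gamma$, and maps injectively to $\uchc$. A cell $\sigma$ of $\uchc$ over a cube $C$ and a direction $d$ of $C$ determine a cell $(\sigma,d)$ of the fiber product. Let $A$ be the set of blocks, and let $A(\sigma)$ be the set of blocks that contain one of the cells $(\sigma,d)$.

\begin{lemma}\label{lem:blocks}
This assignment is a labelling.
\end{lemma}
\begin{proof}
Equivariance and (L2) are clear. The cells $(\sigma,d)$ have the same image in $\uchc$, so they lie in distinct blocks. This proves (L1). Suppose that $s,t\in\co(\sigma)$ and $A(s)=A(t)$. Let $d$ and $d'$ be the directions of $s$ and $t$ transverse to $\sigma$. Then $(s,d)$ and $(t,d')$ lie in the same block, and each has a horizontal facet that maps onto $\sigma$. These facets coincide, because the block maps injectively. Hence $s=t$, which proves (L3).
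\end{proof}

\begin{proposition}\label{prop:vcs}
The group $G$ is Gromov hyperbolic and virtually compact special. If $Y\to X$ is an immersion of a compact complex, then the fundamental group of each component of $Y_\Gamma$ over the chosen component of $\hc$ is quasiconvex in $G$.
\end{proposition}
\begin{proof}
Let $\varphi:\uchc\to\hh$ be the map given by Lemma~\ref{lem:blocks} and Proposition~\ref{prop:rep}. It is a quasi-isometric embedding by Proposition~\ref{prop:bent}. So $\uchc$ and $G$ are hyperbolic (see \cite[Theorem III.H.1.9]{BH99}).

For a lift $\psi:\widetilde{Y_\Gamma}\to\uchc$, the composition $\varphi\circ\psi$ is again $\pi/2$-bent, hence a quasi-isometric embedding. Since $\varphi$ and $\psi$ are $1$-Lipschitz, $\psi$ is a quasi-isometric embedding too. This proves quasiconvexity.

For virtual specialness we use induction on the number of cubes, with the graph of spaces from the proof of Proposition~\ref{prop:aspherical}. We have just seen that its edge groups are quasiconvex. The vertex groups coming from $X'_\Gamma$ are virtually compact special by induction. Those coming from $C_\Gamma$ are subgroups of $\Gamma$ that act cocompactly on faces of $P$. They are quasiconvex in $\Gamma$, hence virtually compact special by \eqref{item:BHW} and \eqref{item:HW} in Theorem~\ref{thm:special}. We conclude by \eqref{item:Wise} in the same theorem.
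\end{proof}

\subsection{Reduction to finitely many labels}\label{subsec:finite}

\begin{lemma}\label{lem:finite}
There is a labelling by a finite $G$-set.
\end{lemma}
\begin{proof}
Let $A$ be the set of blocks. It has finitely many $G$-orbits, since $E_\Gamma$ is compact. The stabilizer $G_a$ of a block $a$ is quasiconvex, hence separable, by Proposition~\ref{prop:vcs} and Theorem~\ref{thm:special}.

Call two distinct blocks \textit{neighbors} if their images contain a common cell. There are finitely many orbits of cells, and each cell lies in the image of finitely many blocks. So there are finitely many $G$-orbits of pairs of neighbors. Choose a representative of each. For each representative of the form $(a,ga)$ we have $g\notin G_a$, so we can choose a subgroup of finite index that contains $G_a$ but not $g$. Let $G'$ be a normal subgroup of finite index contained in all of these. Then no two neighbors lie in the same $G'$-orbit.

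The quotient $G'\backslash A$ is a finite $G$-set. Assign to $\sigma$ the image of $A(\sigma)$ in it. Distinct blocks in $A(\sigma)$ are neighbors, and so are distinct blocks in $A(s)\cup A(t)$ for $s,t\in\co(\sigma)$. Hence (L1)--(L3) still hold.
\end{proof}

We can now prove the general form of Theorem~\ref{mainthm1}.

\begin{theorem}\label{thm:general}
Let $\Gamma<\Lambda_n$ be a Charney--Davis lattice and let $X$ be a compact cubical complex compatible with $\Gamma$. Then each component of $\hc$ is aspherical, and its fundamental group $G$ is virtually compact special. For some $N$ there are a faithful convex cocompact representation $G\to\Lambda_N$ and an equivariant embedding $\uchc\to\hh^N$ which is isometric on each cell.
\end{theorem}
\begin{proof}
The first statement is contained in Propositions~\ref{prop:aspherical} and~\ref{prop:vcs}. Lemma~\ref{lem:finite} and Proposition~\ref{prop:rep} give a homomorphism $\rho:G\to\mathrm O(q_N,\oo)$ and a $\rho$-equivariant $\pi/2$-bent map $\varphi:\uchc\to\hh^N$. By Proposition~\ref{prop:bent}, $\varphi$ is an injective quasi-isometric embedding. Since $G$ acts freely and cocompactly on $\uchc$, the representation $\rho$ is faithful and convex cocompact. Finally, $\rho\oplus\det\rho$ takes values in $\Lambda_{N+1}$.
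\end{proof}

\begin{remark}
Suppose $X$ is a subcomplex of $[0,1]^m$, with $m\geq n$. Then the coordinate directions form a labelling with trivial action. So $G$ embeds in $\Lambda_{m+1}$, and the construction of the embedding uses no separability.
\end{remark}

\section{Hyperbolization inside a given manifold}\label{sec:inside}

In this section the ambient lattice is fixed. We construct suitable hyperbolizing lattices in \S\ref{subsec:deep} and the embedding in \S\ref{subsec:embed}. We derive the homological consequences in \S\ref{subsec:homology}, and prove optimality in \S\ref{subsec:sharp}. Note that the proofs in \S\ref{subsec:aspherical} use only that $\Gamma$ has width at least $w$ with $\cosh w>3$. So they apply to the lattices constructed below.

\subsection{Wide hyperbolizing lattices}\label{subsec:deep}
We must work inside a subgroup which need not be a congruence subgroup. The issue is to make the intersections of the $Y_i$ connected. Results of this kind are due to Haglund--Wise \cite{HW12}, and, for symmetric hyperbolizing cubes, to Bustamante--Reyes--Riolo \cite{BRR26}. The version we need follows quickly from Proposition~\ref{prop:bent}.

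\begin{lemma}\label{lem:deep}
Let $V_0$ be a quadratic space over a totally real field $k\neq\qq$, of signature $(n,1)$ and with definite other conjugates. Let $e_0,\dots,e_n$ be an orthogonal basis with $e_0$ timelike. Let $\Gamma_1<\SO_0(n,1)$ be commensurable with $\SO(V_0,\oo)$, and let $w>0$. Then $\Gamma_1$ contains a hyperbolizing lattice $\Gamma$ of width at least $w$ for which all the faces $F_\Gamma$ are connected.
\end{lemma}
\begin{proof}
We may assume that $\cosh w>3$ and that $\ip{e_i}{e_i}\in\oo$ for all $i$. Let $\gamma$ be integral and congruent to the identity modulo an integer $m$. For $i,j\geq1$, the number $\ip{\gamma e_i}{e_j}-\ip{e_i}{e_j}$ lies in $m\oo$, and its other conjugates are bounded independently of $\gamma$ and $m$. Taking norms, we see that it is zero or bounded below in absolute value by a quantity that tends to infinity with $m$. If it is zero and $i=j$, then $\gamma e_i=e_i$, by definiteness of a conjugate form. So, passing to a subgroup of finite index, we may assume that $\Gamma_1$ is torsion-free and that for all $\gamma\in\Gamma_1$ and all $i,j$ one of the following holds:
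\begin{itemize}
\item $\gamma H_i$ and $H_j$ are at distance at least $w$;
\item $i\neq j$, and $\gamma H_i$ is orthogonal to $H_j$;
\item $i=j$ and $\gamma e_i=e_i$.
\end{itemize}
It follows that in every finite cover of $\hh^n/\Gamma_1$ the images of the $H_i$ are closed, embedded, two-sided and pairwise orthogonal.

For $J\subseteq\{1,\dots,n\}$ let $H^J=\bigcap_{i\notin J}H_i$. Its image $M^J$ in $\hh^n/\Gamma_1$ is a closed totally geodesic submanifold of dimension $|J|$, which we base at the point $M^\varnothing$. By induction on $|J|$ we construct based connected finite covers $Y^J\to M^J$ with the following property. For $J'\subseteq J$ the inclusion $M^{J'}\to M^J$ lifts to a based embedding $Y^{J'}\to Y^J$, and in $Y^J$ we have
\begin{equation}\label{eq:intersections}
Y^{J'}\cap Y^{J''}=Y^{J'\cap J''}\qquad\text{for all } J',J''\subseteq J.
\end{equation}

Let $Y^\varnothing$ be a point. For $J\neq\varnothing$, glue the manifolds $Y^{J'}$, $J'\subsetneq J$, along the embeddings already constructed. By \eqref{eq:intersections} we obtain a compact connected space $D$ in which each $Y^{J'}$ embeds, with the same intersection pattern. The natural map $D\to M^J$ lifts to a map $\varphi:\widetilde D\to H^J$.

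Each component of the preimage of $Y^{J'}$ in $\widetilde D$ is mapped isometrically onto a translate of $H^{J'}$. Cut it along the preimages of the hypersurfaces $Y^{J'\setminus\{j\}}$, $j\in J'$. By \eqref{eq:intersections} and Lemma~\ref{lem:faces}, the resulting polyhedra make $\widetilde D$ a right-angled complex of width at least $w$. Let $\sigma$ be one of the polyhedra coming from $J'$. Then $\co(\sigma)$ consists of two cells for each $j\in J\setminus J'$ with $J'\cup\{j\}\neq J$. Their normals are the two unit normals of the translate of $H_j$ containing $\varphi(\sigma)$. Taking these pairs as classes, we see that $\varphi$ is $\pi/2$-bent.

By Proposition~\ref{prop:bent}, $\pi_1(D)$ injects in $\Gamma_1$ as a quasiconvex subgroup, and $D$ embeds in $H^J/\pi_1(D)$. By Theorem~\ref{thm:special} this subgroup is separable in $\Gamma_1$, hence in $\pi_1(M^J)$. Scott's criterion gives a finite cover $Y^J$ of $M^J$ in which $D$ embeds. This completes the induction.

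Let $\Gamma=\pi_1(Y^{\{1,\dots,n\}})$. Then $\bigcap_{i\notin J}Y_i=Y^J$ for each $J$, and this is one point when $J=\varnothing$. If $F$ is a face of $\square^n$ with set of free coordinates $J$, then $F_\Gamma$ is $Y^J$ cut along the $Y^{J\setminus\{j\}}$. For $|J|=1$ it is a circle cut at one point. For $|J|\geq2$, each component of $F_\Gamma$ meets $\partial F_\Gamma$ because $Y^J$ is connected, and $\partial F_\Gamma$ is connected by induction. So all faces are connected, including $\hq$ itself.
\end{proof}

\subsection{The embedding}\label{subsec:embed}
Let $X$ be a cubical complex with a folding $f:X\to\square^n$. A \textit{marking} assigns a mark to each edge, so that opposite edges of a square have the same mark, while distinct edges of the same color with a common vertex have distinct marks. If no hyperplane self-osculates, then one can mark each edge by its dual hyperplane. So the next statement contains the existence part of Theorem~\ref{mainthm2}.

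\begin{proposition}\label{prop:embed}
Let $X$ be a compact connected cubical complex with a folding to $\square^n$, $n\geq2$, and a marking. Let $r$ be the number of colors for which more than two marks are used. Let $M$ be a closed arithmetic hyperbolic manifold of simplest type, of dimension $N\geq\max\{4,n+r\}$. Then there are a hyperbolizing lattice $\Gamma$ with connected faces and an orientable finite cover $M'$ of $M$, such that $\hc$ embeds in $M'$ as a retract and $\pi_1(\hc)$ is convex cocompact.
\end{proposition}
\begin{proof}
Let $V$ be the quadratic space defining $M$, over the field $k$. An indefinite rational form in at least five variables is isotropic, and $M$ is closed, so $k\neq\qq$. By Theorem~\ref{thm:special} we can choose a compact special subgroup $\Lambda$ of finite index in $\pi_1(M)\cap\SO_0(V,\oo)$.

Diagonalizing $V$, we find a timelike vector $e_0$ and pairwise orthogonal $k$-subspaces $U_1,\dots,U_n\subseteq e_0^\perp$, where $U_i$ is a plane if color $i$ uses more than two marks and a line otherwise. Choose non-zero vectors $e_i\in U_i$. Let $V_0$ be the span of $e_0,\dots,e_n$, and let $\hh^n\subseteq\hh^N$ be the corresponding subspace. We extend isometries of $V_0$ and of the $U_i$ by the identity on their orthogonal complements.

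Give one mark to any color that does not occur in $X$. For each mark $a$ of color $i$ choose a $k$-rational isometry $R_{i,a}$ of $U_i$, so that for fixed $i$ the vectors $R_{i,a}e_i$ are distinct. This is possible because a plane has infinitely many rational rotations, and a line has the isometries $\pm1$. Let $\theta\in(0,\pi/2]$ be a lower bound for the angles between these vectors, and choose $w$ satisfying \eqref{eq:threshold}. Note that $\cosh w>3$.

For a tuple $\mathbf a=(a_1,\dots,a_n)$ consisting of one mark of each color, let $R_{\mathbf a}=\prod_iR_{i,a_i}$. This is a rational isometry fixing $e_0$, so it preserves $\hh^N$ and commensurates $\Lambda$. Hence
\[
\Gamma_1=\{\gamma\in\SO_0(V_0\otimes\rr)\mid R_{\mathbf a}\gamma R_{\mathbf a}^{-1}\in\Lambda\text{ for all }\mathbf a\}
\]
is commensurable with $\SO(V_0,\oo)$. Let $\Gamma<\Gamma_1$ be given by Lemma~\ref{lem:deep}. Each $R_{\mathbf a}$ induces a totally geodesic immersion $\iota_{\mathbf a}:M_\Gamma\to\hh^N/\Lambda$. If $\mathbf a$ and $\mathbf a'$ differ only in the $i$th entry, then $R_{\mathbf a}=R_{\mathbf a'}$ on $H_i$, and so $\iota_{\mathbf a}=\iota_{\mathbf a'}$ on $Y_i$.

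A cube $C$ of $X$ determines one mark for each color that occurs among its edges. Extend these marks to a tuple $\mathbf a$, and consider the composition of $C_\Gamma\subseteq\hq\to M_\Gamma$ with $\iota_{\mathbf a}$. If color $i$ does not occur in $C$, then $C_\Gamma$ maps into $Y_i$. So the composition does not depend on the extension. These maps therefore agree on common faces, and define a map $\iota:\hc\to\hh^N/\Lambda$. The space $\hc$ is connected, and $\iota$ lifts to a map $\varphi:\uchc\to\hh^N$ which is isometric on cells.

We claim that $\varphi$ is $\theta$-bent. Let $\sigma$ be a cell over $C$, let $p\in\sigma$, and let $x\in M_\Gamma$ be the image of $p$. An element $s\in\co(\sigma)$ corresponds to a cube $C_s$ that has $C$ as a facet, and has one additional color $i$. We partition $\co(\sigma)$ according to this color, so no cell contains two elements of a class. Let $n_i$ be the unit normal to $Y_i$ at $x$, on the side determined by $f(C)$. Regarded as a tangent vector at $\varphi(p)$, the vector $\nu_s$ projects to $d\iota_{\mathbf a}(n_i)$, for any tuple $\mathbf a$ extending the marks of $C_s$.

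If $s$ and $t$ have different additional colors, then one tuple serves for both, so $\nu_s$ and $\nu_t$ are orthogonal. Suppose $s\neq t$ have the same additional color $i$. Since links are simplicial, $C_s$ and $C_t$ have distinct edges of color $i$ at a vertex of $C$, with marks $a\neq a'$. Use tuples $\mathbf a$ and $\mathbf a'$ that differ only in this entry, and lift $x$ to $\tilde x\in H_i$. Then $R_{\mathbf a}\tilde x=R_{\mathbf a'}\tilde x$, and the angle between $\nu_s$ and $\nu_t$ equals the angle between $R_{i,a}e_i$ and $R_{i,a'}e_i$. This proves the claim.

By Proposition~\ref{prop:bent}, $\iota$ identifies $G=\pi_1(\hc)$ with a convex cocompact subgroup of $\Lambda$, and $\hc$ embeds in $\hh^N/G$. By Theorem~\ref{thm:special} and Scott's criterion, there is a subgroup $\Lambda'$ of finite index in $\Lambda$ which contains $G$, retracts onto $G$, and is such that $\hc$ embeds in $M'=\hh^N/\Lambda'$. By Proposition~\ref{prop:aspherical}, $\hc$ is aspherical. So the retraction is induced by a map $M'\to\hc$ whose restriction to $\hc$ is homotopic to the identity. As $\hc$ is a subpolyhedron of $M'$, this map is homotopic to a retraction.
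\end{proof}

\subsection{Prescribing homology}\label{subsec:homology}
We use the following observation, which goes back to Williams \cite{Wil63} (see also \cite[\S1]{DJ91}). Let $p:Z\to B$ be a map from a finite polyhedron to a finite simplicial or cubical complex. Say that $p$ has \textit{degree one on cells} if, for each closed cell $c$, the preimage $p^{-1}(c)$ is a subpolyhedron which is a connected orientable manifold of dimension $\dim c$, has boundary $p^{-1}(\partial c)$, and maps to $c$ with degree $\pm1$. Orient it so that the degree is $1$. Sending $c$ to the fundamental chain of $p^{-1}(c)$ defines a chain map, which is a right inverse of $p$ up to chain homotopy. So $p$ is split surjective on homology and split injective on cohomology, with any constant coefficients.

If $X$ is folded and $\Gamma$ has connected faces, then $g_X:\hc\to X$ has degree one on cells. Indeed, the degree over a cube equals up to sign the degree over any of its facets, and a vertex has one preimage.

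The next lemma replaces Gromov's construction. It does not give non-positive curvature, which we no longer need, but it avoids self-osculation.

\begin{lemma}\label{lem:model}
Let $n\geq2$ and let $K$ be a finite connected simplicial complex of dimension at most $n$. Then there is a compact connected cubical complex $X$, which folds to $\square^n$ and has no self-osculating hyperplane, with a map $X\to K$ of degree one on cells.
\end{lemma}
\begin{proof}
Let $L$ be the barycentric subdivision of the $(n-1)$-skeleton of $K$. Its vertex set $\mathcal V$ is the disjoint union of the sets $\mathcal V_1,\dots,\mathcal V_n$, where $\mathcal V_i$ consists of the barycenters of the $(i-1)$-simplices. Let
\[
X_0=\{x\in[0,1]^{\mathcal V}\mid \{v\mid x_v>0\}\text{ is a simplex of $L$, and }\max_vx_v=1\}.
\]
This is a subcomplex of the cube, and radial projection identifies it with $L$.

For an $n$-simplex $s$ of $K$, let $L_s\subseteq L$ be its subdivided boundary, with vertex set $\mathcal V_s$. Let
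\[
Q_s=\{x\in[0,2]^{\mathcal V_s}\mid\{v\mid0<x_v<2\}\text{ is empty or a simplex of }L_s\},
\]
subdivided into unit cubes, and let $D_s=Q_s\cap[0,1]^{\mathcal V_s}$. Then $D_s$ is the cone on $L_s$, so it is an $n$-disk whose boundary is the copy of $L_s$ in $X_0$. The space $Q_s$ is the standard closed connected $n$-manifold associated with the sphere $L_s$ (see \cite[Chapter 1]{Dav08}). It is tiled by the images of $D_s$ under the group generated by the reflections $x_v\mapsto2-x_v$. Orienting the tiles according to the parity of the number of reflections shows that $Q_s$ is orientable.

Let $X$ be obtained from $X_0$ by attaching $Q_s\setminus\operatorname{int}D_s$ along $\partial D_s$, for each $s$. Extend the homeomorphism from $X_0$ to the $(n-1)$-skeleton of $K$ by mapping the interior of $Q_s\setminus\operatorname{int}D_s$ to the interior of $s$. The resulting map has degree one on cells.

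Let $f_i(x)$ be the distance from $\sum_{v\in \mathcal V_i}x_v$ to $2\zz$. On each cube of $X$ at most one term of this sum varies, and the others are integers. So $(f_1,\dots,f_n)$ is a folding.

Finally, consider the cube with one coordinate for each $v\in \mathcal V$ and one for each pair $(v,s)$ with $v\in \mathcal V_s$. It contains $X_0$. Send $x\in Q_s\setminus\operatorname{int}D_s$ to the point with coordinate $\min\{x_v,1\}$ at $v$ and $\max\{x_v-1,0\}$ at $(v,s)$, for $v\in \mathcal V_s$, and with all other coordinates zero. This embeds $X$ as a subcomplex of the cube. Hence its links are simplicial and no hyperplane self-osculates.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:homology}]
Apply Lemma~\ref{lem:model} with $n=\lfloor N/2\rfloor$, and then Proposition~\ref{prop:embed}. In the composition $M'\to\hc\to X\to K$, the first map is a retraction and the other two have degree one on cells.
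\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:torsion}]
Choose a finite connected $2$-complex $K$ with $H_1(K;\zz)=T$, and let $X_1$ be given by Lemma~\ref{lem:model} with $n=2$. Let $X$ be the product of $X_1$ with $N-4$ cycles of length four. Then $X$ folds to $\square^{N-2}$. Mark the edges of $X_1$ by their hyperplanes, and the edges of each cycle alternately by two marks. This gives a marking of $X$ with $r\leq2$, so Proposition~\ref{prop:embed} applies. We obtain an orientable cover $M'$ such that $H_*(X;\zz)$ is a direct summand of $H_*(M';\zz)$.

By the K\"unneth formula, $T$ is a direct summand of $H_j(X;\zz)$ for $1\leq j\leq N-3$. By Poincar\'e duality and universal coefficients, $H_{N-2}(M';\zz)$ and $H_1(M';\zz)$ have isomorphic torsion subgroups. This gives the remaining degree.
\end{proof}

\subsection{Optimality of the dimension}\label{subsec:sharp}
Let $\Theta$ be the complete bipartite graph $K_{3,3}$, folded to $[0,1]$. The product $\Theta^n$ folds to $\square^n$, is non-positively curved, and has no self-osculating hyperplane.

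\begin{proposition}\label{prop:sharp}
Let $X=\Theta^n$ and let $\Gamma<\SO_0(n,1)$ be any hyperbolizing lattice. If $\pi_1(\hc)$ is isomorphic to a convex cocompact subgroup of $\operatorname{Isom}(\hh^N)$, then $N\geq2n$.
\end{proposition}
\begin{proof}
The links of cells in $\hc$ are those of $X$, namely spherical joins of $3$-point sets. So $\hc$ is locally $\cat{-1}$. Let $v$ be a vertex of $\Theta$ that folds to $0$. For each of the three edges $a$ at $v$, choose a combinatorial immersion $\rr\to\Theta$ sending $0$ to $v$ and $[0,1]$ to $a$. For each tuple $\mathbf a$ of $n$ such edges, the product of these maps is a local isometry $\rr^n\to X$.

The space $(\rr^n)_\Gamma$ is a complete hyperbolic manifold. So we get maps
\[
h_{\mathbf a}:\hh^n\to(\rr^n)_\Gamma\to\hc,
\]
where the first map is the universal covering. We normalize it so that $H_i$ goes to the hypersurface over the $i$th coordinate hyperplane, respecting positive sides. If $\mathbf a$ and $\mathbf a'$ differ only in the $i$th entry, then $h_{\mathbf a}=h_{\mathbf a'}$ on $H_i$.

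Restrict each $h_{\mathbf a}$ to the orthant on the positive side of all the $H_i$. These $3^n$ restrictions glue to a map from the infinite hyperbolic cone over $J$ to $\hc$, where $J$ is the join of $n$ sets of three points. Pull back the cell structure of $\hc$ to the cone. On the link of each cell, our map is the inclusion of a join of $2$-point and $3$-point sets, factor by factor, in a join of $3$-point sets. The image is a full subcomplex, so the map is a local isometry. It therefore lifts to an isometric embedding in $\uchc$ (see \cite[Proposition II.4.14]{BH99}).

Thus $J$ embeds in the Gromov boundary of $\pi_1(\hc)$, and hence in $\partial\hh^N=S^{N-1}$. By van Kampen's theorem \cite{vK33}, $J$ does not embed in $S^{2n-2}$. So $N\geq2n$.
\end{proof}

\end{document}
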